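\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\def\Aut{\textsf{Aut}}
\def\red{\textsf{red}}
\def\rank{\textsf{rank}}
\def\Z{\mathbb{Z}}
\def\calE{\mathcal{E}}
\let\phi\varphi

\begin{document}

\title{Whitehead minimization in quasi-linear time,\\
and Whitehead equivalence in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the Whitehead minimization problem for a word of length $n$ in a free group of rank $r$ in time $O(r^5n\log^2n)$, where earlier bounds were quadratic in $n$. The same bound holds for subgroups of bounded rank. For a word given by a straight-line program, we solve the problem in time polynomial in $r$ and in the size of the program. We also show that an automorphic orbit contains $O_r(n^{4r^2})$ words of minimum length $n$. This answers a question of Myasnikov and Shpilrain, and implies that automorphic equivalence of words is decidable in polynomial time in every fixed rank.
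\end{abstract}

\bigskip

Let $F$ be a free group of rank $r\ge2$ with basis $A$. Whitehead's algorithm \cite{Wh,LS} decides in two steps whether two words lie in the same orbit of $\Aut(F)$. It first solves the \textit{Whitehead minimization problem} (WMP): find a shortest element of a given orbit, and an automorphism leading to it. It then explores the set of all shortest elements of the orbit.

Roig, Ventura and Weil \cite{RVW} solved the WMP in time $O(n^2r^3)$ for words of length $n$, and in time $O((n^2r^4+n^3r^2)\log(nr))$ for subgroups, by choosing each Whitehead automorphism with a min-cut computation. To our knowledge, the general bound for words has remained quadratic in $n$, see \cite{Kgen}. The obstacle is that a word such as $ab^n$ needs linearly many Whitehead automorphisms. The same obstacle arises for words compressed by straight-line programs. Kapovich \cite{Kcomp} recently showed that primitivity of such words is in \textsf{NP} in each fixed rank, and in \textsf{P} in rank 2. He asked whether it is in \textsf{P} in higher rank, and what the complexity of the compressed WMP is.

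As for the second step, Myasnikov and Shpilrain \cite{MS} asked whether, in fixed rank, the number of shortest words in an orbit is polynomial in their length. They proved this in rank 2, see also Khan \cite{Khan}. Lee \cite{Lee} proved it in any rank when the generators occur with pairwise distinct multiplicities. No polynomial algorithm for the equivalence problem seems to have been known in any rank $r\ge3$.

We prove three results. The WMP for words can be solved in time $O(r^5n\log^2n)$, which improves on \cite{RVW} whenever $r=o(\sqrt n/\log n)$; for a subgroup, the bound is multiplied by its rank (Theorem~\ref{main1}). The WMP remains fully polynomial for compressed words, which answers both of Kapovich's questions (Theorem~\ref{main2}). And the number of shortest words is polynomial with no hypothesis on the orbit (Theorem~\ref{main3}). There are three ingredients:
\begin{itemize}
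\item[(1)] we minimize over all cuts of the boundary of $F$, and show that once each edge of a graph is optimal modulo the lighter edges, a local cut halves the excess weight of some edge;
\item[(2)] we optimize modulo the lighter edges by sliding their endpoints, using scaling to control the cost;
\item[(3)] we show that crossing minimum cuts span a surface whose interior the word avoids, so that they can be untangled by automorphisms fixing the word.
\end{itemize}

Several ideas are borrowed. Boundary cuts were used for line patterns by Cashen and Macura \cite{CM}, and marked graphs and their blow-ups come from Culler and Vogtmann \cite{CV}. Our complete graphs are a version of the structure trees of Dicks and Dunwoody \cite{DD}. Lee already orders generators by multiplicity, and the outer loop of our algorithm is modeled on greedy lattice reduction \cite{NS}. Other sources are credited where they are used.

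Section~\ref{s1} sets up the notation. Sections~\ref{s2}, \ref{s3} and~\ref{s4} treat the three ingredients in turn, and Section~\ref{s5} derives the theorems.

All algorithms are deterministic. For uncompressed inputs we count operations on integers of $O(\log n)$ bits, so bit costs are larger by a polylogarithmic factor. As in \cite{RVW}, we discard unused letters, so that $r\le n$, and we output automorphisms as products. Constants in $O_r(\cdot)$ depend on $r$ only.

\section{Cuts and marked graphs}\label{s1}

We fix a non-trivial finitely generated subgroup $H$ of $F$. A word $u$ is handled by letting $H=\langle u\rangle$.

\subsection{The weight of a cut}

A \textit{cut} is a clopen subset of the boundary $\partial F$. A cut $U$ \textit{splits} a set if that set meets both $U$ and $U^c$. It \textit{crosses} a cut $V$ if it splits both $V$ and $V^c$; otherwise $U$ and $V$ are \textit{nested}. Cuts form a vector space over $\Z/2$ under symmetric difference, written $+$. The \textit{span} of a family of cuts is the subspace generated by $\partial F$ and by all $F$-translates of its members.

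The \textit{weight} $f(U)$ is the number of cosets $gH$ such that $U$ splits $g\partial H$. It is invariant under translation and complement. Checking one coset at a time gives
\begin{equation}\label{sub}
\begin{split}
f(U\cap V)+f(U\cup V)&\le f(U)+f(V),\\
f(U\setminus V)+f(V\setminus U)&\le f(U)+f(V).
\end{split}
\end{equation}

A \textit{marked graph} is a finite connected based graph $G$ whose fundamental group is identified with $F$. An oriented edge $e$ of its universal cover $T$ defines the cut $[e]$ of the ends towards which it points. For a set $C$ of edges with a common origin, we let $[C]=\bigcup_{e\in C}[e]$ and call this cut \textit{local}. We apply the vocabulary of cuts to edges of $T$ and, through their lifts, to edges of $G$.

Let $\Gamma$ be the core of the cover of $G$ associated with $H$. The weight of an edge of $G$ is the number of edges of $\Gamma$ above it. The weight of $[C]$ is the number of vertices of $\Gamma$ whose link meets both $C$ and its complement, that is, a capacity in the Whitehead hypergraph of \cite{RVW}. If $G$ is a rose, then $\Gamma$ is the cyclically reduced Stallings graph of $H$ in the corresponding basis. Since the Euler characteristic of $\Gamma$ is fixed, the WMP amounts to finding a \textit{minimal rose}: one of least total weight.

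\begin{lemma}\label{leaf}
The edges of $T$ crossed by a cut $U$ form a finite subtree. If there are none, then $U$ is local. Otherwise there is an edge cut $E$ such that $V_1=E\cap U$ and $V_2=E\setminus U$ are local, and
\begin{itemize}
\item[(a)] $f(V_1)+f(V_2)\le f(E)+f(U)$;
\item[(b)] for $\{i,j\}=\{1,2\}$, the cut $U+V_j$ crosses fewer edges than $U$ and has weight at most $f(U)+f(E)-f(V_i)$.
\end{itemize}
\end{lemma}

\begin{proof}
Being clopen, $U$ splits $[e]$ for only finitely many $e$ pointing away from the base vertex. If it crosses two edges, it crosses those in between. If it crosses none, direct each edge that has a split side towards that side. There is no infinite directed ray, so some vertex has no outgoing edge, and $U$ is local there.

Otherwise take a leaf of the subtree, and let $E$ be the side containing it of the adjacent crossed edge. For any other edge $d$ leaving the leaf, $U$ splits $[d]^c\supseteq E^c$, hence does not split $[d]$. So $V_1$ and $V_2$ are local. A coset contributes to $f(V_1)+f(V_2)-f(E)$ only if $U$ splits $E\cap g\partial H$. It then contributes 2 if $g\partial H\subseteq E$, and 1 otherwise. Two leaves give disjoint sets $E$, so their two quantities add up to at most $2f(U)$, and one of them satisfies (a).

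The inequality in (b) is (\ref{sub}). The cut $U+V_j$ does not split $E$ and agrees with $U$ outside $E$. So every edge it crosses has a side disjoint from $E$ and is crossed by $U$, while $E$ is no longer crossed.
\end{proof}

\begin{fact}\label{GH}
Consider the function $C\mapsto f([C])$ at a vertex of valence $v$. With $v-1$ min-cut computations one finds a \textit{Gomory--Hu tree} \cite{GH,GR}: a tree on the $v$ outgoing edges, in which deleting any edge $xy$ gives a bipartition of least weight among those separating $x$ from $y$. These bipartitions are nested, so the vertex can be replaced by a tree whose edges realize them. We call \textit{blow-up} the result of doing this at every vertex of $G$.

Up to complement, a set $C$ is the sum of the bipartitions attached to the edges $xy$ that it separates. Hence every local cut $V$ of $G$ lies in the span of the edges of weight at most $f(V)$ of the blow-up.
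\end{fact}

\subsection{Ordering the edges}

Let $\Delta$ be a subgraph of $G$ containing all vertices, and let $S$ be the span of the edges outside $\Delta$. A \textit{piece} is a component $T'$ of the preimage of $\Delta$ in $T$. Its \textit{pegs} are the oriented edges that start in $T'$ and do not belong to it. If $K$ is the stabilizer of $T'$, then $\partial F$ is the disjoint union of $\partial K$ and of the cuts of the pegs. Let $\kappa(\Delta)$ be the sum of $\max(2\,\rank-1,0)$ over the components of $\Delta$.

\begin{lemma}\label{span}
A cut lies in $S$ if and only if it splits none of the sets $\partial K$. The number $\kappa(\Delta)$ is a non-increasing function of $S$ alone, independent of $G$.
\end{lemma}

\begin{proof}
Two distinct ends are separated by an edge outside $\Delta$ exactly when they do not lie in a common $\partial K$. By compactness, the cuts splitting no $\partial K$ are therefore the Boolean combinations of such edges. These form $S$, because the intersection of nested cuts $U,V$ is one of $\emptyset$, $U$, $V$, $U+V+\partial F$.

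If $S\subseteq S'$, it follows that each non-trivial stabilizer $K'$ for $S'$ is contained in a stabilizer $K$ for $S$. By Kurosh's theorem, $K$ is the free product of a free group and of representatives of the conjugacy classes of the $K'$ it contains. So these contribute at most $2\,\rank(K)-1$.
\end{proof}

Given an ordering $e_1,\ldots,e_k$ of the edges of $G$, let $S_i$ be the span of $e_1,\ldots,e_i$ and let $G_i$ be $G$ without these edges. The \textit{index} of $e_i$ is $\kappa(G_{i-1})-\kappa(G_i)$. It is 2 if $e_i$ is non-separating in a component of $G_{i-1}$ of rank at least 2. It is 0 if $e_i$ separates its component and one side is a tree, which by Lemma~\ref{span} means that $e_i\in S_{i-1}$. It is 1 otherwise.

Repeating each weight $f(e_i)$ according to its index gives a list of $2r-1$ numbers. When the edges are sorted by increasing weight, we call this list the \textit{profile} $n_1\le\cdots\le n_{2r-1}$ of $G$.

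\begin{fact}\label{sort}
When two consecutive edges are exchanged, the index of the one that comes earlier as a result does not decrease, and the sum of their indices is unchanged. So the profile is termwise at most the increasing rearrangement of the list given by any other ordering.
\end{fact}

Edges of index 0 form a forest, since the first edge of a cycle has positive index. To \textit{prune} $G$ is to sort its edges by weight and collapse this forest. This preserves the profile, the cuts of the remaining edges, and the span $S(G,t)$ of the edges of weight at most $t$, for each $t$. A pruned graph has at most $2r-1$ edges.

\subsection{Complete graphs and minimal roses}

We say that $G$ is \textit{complete} if every cut $U$ lies in $S(G,f(U))$.

\begin{proposition}\label{rose}
Collapsing a spanning tree of maximum weight in a complete graph yields a minimal rose. Conversely, every minimal rose is obtained from a complete pruned graph by collapsing a spanning tree.
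\end{proposition}

\begin{proof}
Extend a cut $U$ to a clopen subset of $F\cup\partial F$, and let $\tilde U$ be its part in $F$, which is unique up to finite sets. Let $\eta(U)(g)$ be the parity of $|\tilde U+\tilde Ug|$. This defines a linear, translation invariant map $\eta$ from cuts to $H^1(F,\Z/2)$. It sends an edge of any marked graph to the cocycle counting passages through that edge.

Let $B_t$ be the span of all cuts of weight at most $t$. The edges of a rose have independent images, so at most $\dim\eta(B_t)$ of them have weight at most $t$. If $G$ is complete, then $\dim\eta(B_t)$ is $r$ minus the first Betti number of the subgraph of edges of weight greater than $t$. This is the number of edges of weight at most $t$ outside a maximum spanning tree. The resulting rose attains the bound for all $t$, so it is minimal.

Complete graphs exist, by Proposition~\ref{rounds}, which does not rely on the present statement. So every minimal rose $R$ attains the bound for all $t$: its edges of weight at most $t$ give a basis of $\eta(B_t)$. Apply Lemma~\ref{leaf} to $R$ and a non-local cut $U$. The cuts $V_1,V_2$ cannot both be lighter than $E=V_1+V_2$; say $f(V_1)\ge f(E)$. Then $V_2$ and $U+V_2$ have weight at most $f(U)$. By induction, $U$ is a sum of local cuts of weight at most $f(U)$, so the blow-up of $R$ is complete. Prune it, listing the edges of $R$ first in case of ties. Applying $\eta$ shows that they all survive.
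\end{proof}

\section{Halving the excess weight}\label{s2}

In this section $G$ is pruned, with weights $w_1\le\cdots\le w_k$ and spans $S_i$. Its \textit{level} $\lambda$ is the least weight of a cut $U\notin S(G,f(U))$, and is infinite if $G$ is complete.

\subsection{Finding a good local cut}

In an ordered graph, we say that $e_i$ is \textit{settled} if a lift $e$ of $e_i$ satisfies $f([e])\le f(V)$ for every cut $V\in[e]+S_{i-1}$ that is nested with all lifts of $e_1,\ldots,e_{i-1}$.

\begin{proposition}\label{halve}
Suppose that $G$ is not complete. Let $G'$ be an ordered graph with $k$ edges, all settled, with the same spans $S_i$ and with $f(e_i)\le w_i$. Then there are an $i$ with $w_i>\lambda$ and a local cut $V\notin S_{i-1}$ of $G'$ such that $f(V)\le(w_i+\lambda)/2$.
\end{proposition}

\begin{proof}
Let $c$ be the number of $i$ with $w_i\le\lambda$. Then $\lambda$ is the least weight of a cut outside $S_c$. If a local cut outside $S_c$ has weight $\lambda$, we take $i=c+1$. Assume there is none. Choose $U\notin S_c$ of weight $\lambda$ crossing as few edges of the universal cover of $G'$ as possible. Apply Lemma~\ref{leaf}, and say that $E$ lies above $e_i$. Then
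\[f(V_1)+f(V_2)\le f(E)+\lambda\le w_i+\lambda.\]
Lemma~\ref{leaf}(b) and the choice of $U$ give the first statement below, and the second holds because $e_i$ is settled.
\begin{itemize}
\item[(i)] If one of $V_1,V_2$ lies in $S_c$, the other is lighter than $E$.
\item[(ii)] If one of $V_1,V_2$ lies in $S_{i-1}$, the other is not lighter than $E$.
\end{itemize}
Suppose that $i\le c$. Then $V_1+V_2\in S_c$, so both cuts or neither lie in $S_c$. If neither does, both have weight $\lambda$, against our assumption. If both do, then by (i) they have weight less than $w_i\le\lambda$. By definition of $\lambda$ they lie in $S_{i-1}$, contradicting (ii).

So $i>c$. If, say, $V_2\in S_{i-1}$, then $f(V_1)\ge f(E)$ by (ii). Hence $f(V_2)\le\lambda$, and $V_2\notin S_c$ by (i), against our assumption again. Thus neither cut lies in $S_{i-1}$, and we take the lighter one.
\end{proof}

\subsection{The number of rounds}

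Let $\Psi(G)$ be the total number of binary digits of the positive integers among $n_1-\lambda,\ldots,n_{2r-1}-\lambda$.

\begin{lemma}\label{progress}
Let $D_1,\ldots,D_k$ be sets of edges of a marked graph $G'$. Suppose that, for each $j$, the edges in $D_j$ have weight at most $w_j$ and the span of $D_1,\ldots,D_j$ contains $S_j$. Then passing from $G$ to the pruning of $G'$ does not lower the level, and does not increase $\Psi$ or any term of the profile.

Suppose further that $w_i>\lambda$, that $D_1,\ldots,D_{i-1}$ span exactly $S_{i-1}$, and that $D_i$ contains an edge $e\notin S_{i-1}$ with $f(e)\le(w_i+\lambda)/2$. Then $\Psi$ decreases.
\end{lemma}

\begin{proof}
We have $S(G,t)\subseteq S(G',t)$ for all $t$, whence the claim on levels. Order the edges of $G'$ by first appearance in $D_1,D_2,\ldots$, the others coming last. By Lemma~\ref{span}, each term of the resulting list is at most the term of the profile of $G$ in the same position. In the second case, put $e$ first in $D_i$. Then $f(e)$ replaces $w_i$ in position $2r-\kappa(G_{i-1})$. Fact~\ref{sort} concludes.
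\end{proof}

Our algorithm starts from the rose of the basis $A$, of total weight $n$, and repeats the following \textit{round}.
\begin{itemize}
\item[(a)] For $i=2,\ldots,k$, perform \textit{stage} $i$: modify the graph so as to settle $e_i$, without changing the cuts of $e_1,\ldots,e_{i-1}$ or any span $S_j$, and without increasing any weight. Section~\ref{s3} shows how.
\item[(b)] Blow up the graph and prune it.
\end{itemize}

\begin{proposition}\label{rounds}
After $(2r-1)(1+\lfloor\log_2n\rfloor)$ rounds the graph is complete. At the start of each round, its weights are at most $n$ and add up to at most $2n$. The decreases of total weight in all stages add up to at most $2n$.
\end{proposition}

\begin{proof}
The edge $e_1$ is always settled, and later stages keep $e_i$ settled. So Proposition~\ref{halve} applies after (a), unless the graph was complete. By Fact~\ref{GH}, the blow-up has an edge $e\notin S_{i-1}$ of weight at most $(w_i+\lambda)/2$. By Lemma~\ref{progress}, with $D_i=\{e,e_i\}$ and $D_j=\{e_j\}$ otherwise, the round decreases $\Psi$. The same lemma shows that completeness persists.

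The initial profile has terms at most $n$ and sum at most $2n$. Stages preserve indices, which are positive. So by Fact~\ref{sort}, the sum of the profile drops in each round by at least the total decrease in its stages.
\end{proof}

\section{Settling an edge}\label{s3}

\subsection{Moving pegs}\label{moves}

For stage $i$, subdivide each edge of $G_{i-1}$ at its midpoint. This gives a subgraph $\Delta$ without loops. We also call pegs the $m=2(i-1)<4r$ oriented edges outside $\Delta$.

Let $d$ be an oriented edge of $\Delta$, and $C$ a set of pegs with the same origin as $d$. To \textit{move $C$ along $d$} is to reattach these pegs at the other end of $d$. This replaces $[d]$ by $[d]\cup[C]$ and changes the cut of no other edge of the graph. The \textit{gain} of the move is
\[g_d(C)=f([d])-f([d]\cup[C]).\]
By (\ref{sub}), for distinct edges $d,a$ with the same origin,
\begin{align}
g_d(C)+g_d(D)&\le g_d(C\cup D)+g_d(C\cap D),\label{super}\\
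g_d(C)+g_a(D)&\le g_d(C\setminus D)+g_a(D\setminus C).\label{posi}
\end{align}

\begin{lemma}\label{transfer}
Let $g'$ denote the gains after moving $C$ along $d$. Then
\begin{align*}
g'_d(D)&=g_d(C\cup D)-g_d(C),\\
g'_{\bar d}(D)&\le g_{\bar d}(D\setminus C)+g_d(C\setminus D)-g_d(C),\\
g'_a(D)&\le g_a(D\setminus C)+g_d(D\cap C)
\end{align*}
for each edge $a\ne\bar d$ starting at the end of $d$. For all other edges, $g'_a(D)=g_a(D)$.
\end{lemma}

\begin{proof}
The equalities follow from the definition. With cuts taken before the move, the first inequality is (\ref{sub}) for $[d]$ and $([d]\setminus[D\setminus C])\cup[C\setminus D]$. The second is (\ref{sub}) for $[d]$ and $[a]\cup[D\setminus C]\cup[D\cap C]$.
\end{proof}

\begin{lemma}\label{global}
If no gain is positive, then every edge $e$ of a piece has least weight among the cuts that differ from $[e]$ by finitely many pegs of that piece.
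\end{lemma}

\begin{proof}
Let $V\ne[e]$ be such a cut. Among the vertices carrying a peg on which they differ, choose one farthest from the midpoint of $e$. Let $D$ be the set of these pegs at this vertex, and $d$ the edge leaving it towards that midpoint. After complementing both cuts if necessary, $V\setminus[d]=[D]$. By (\ref{sub}), $f(V\cap[d])\le f(V)+g_d(D)\le f(V)$, and we conclude by induction.
\end{proof}

It therefore suffices to make moves until no gain is positive, and then to collapse one half of each subdivided edge. Moves preserve the $S_j$, and by the lemma no weight has increased. Moreover $e_i$ is settled. Indeed, a cut $V$ as in the definition splits the set $\partial K$ of the piece containing $e$, so, being nested with the pegs, it splits none of them. As $V+[e]$ does not split $\partial K$, it is a finite union of pegs or the complement of one.

An \textit{arc} is a component of the preimage of $\Delta$ in $\Gamma$ that contains no branch vertex of $\Gamma$ and is not a circle. It is a path, possibly empty, between lifts of two pegs $p$ and $q$. If its label is $\gamma$, and $p$ and $q$ travel along paths $z$ and $y$, its label becomes $\red(\bar z\gamma y)$.

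\subsection{Uncompressed inputs}

We run \textit{phases} with $\theta=n,n/2,n/4,\ldots$, the last being the first with $\theta<1/m$. In a phase, as long as $g_d(C)-\theta|C|$ is positive for some $d$ and $C$, we choose such a $d$ and move a set $C$ maximizing this quantity. Thus $g_d(C)\le2\theta|C|$ for all $d,C$ when a phase starts, and no gain is positive after the last phase. A \textit{reversal} occurs when a peg moves along $d$ and its previous move in the phase was along $\bar d$.

\begin{lemma}\label{reversal}
A phase contains at most $m$ reversals.
\end{lemma}

\begin{proof}
Let $\mu_d(D)$ be $\theta$ times the number of pegs in $D$ for which moving along $d$ would not be a reversal. Let
\[\Phi=\sum_d\max_D\,\bigl(g_d(D)-\mu_d(D)\bigr)\ge0.\]
By (\ref{posi}), inclusion-minimal maximizers for distinct edges are disjoint. So initially $\Phi\le\theta m$.

Consider a move of $C$ along $d$ with $b$ reversals, and let $\delta=g_d(C)-\theta|C|$. We use Lemma~\ref{transfer}. The term of $d$ drops by at least $g_d(C)-\mu_d(C)=\delta+\theta b$. The term of $\bar d$ does not increase, since $g_d(C\setminus D)\le g_d(C)$. For the other edges $a$ leaving the end of $d$, choose disjoint maximizers $D_a$ after the move. Their terms increase in total by at most $\sum_a(g_d(D_a\cap C)-\theta|D_a\cap C|)$, which is at most $\delta$ by (\ref{super}) and the choice of $C$. No other term increases. So $\Phi$ drops by at least $\theta b$.
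\end{proof}

Between reversals, pegs travel along reduced paths. The next lemma lets us compute gains during that time without rewriting the arcs.

\begin{lemma}\label{data}
Let $\gamma_1,\ldots,\gamma_s$ be reduced words on $O(r)$ letters, and let $N=\sum(|\gamma_i|+1)$. Let $y,z$ be reduced words, initially empty, to which letters are appended in any order. In total time $O(N+r(1+|y|+|z|))$, one can maintain the number of words $\red(\bar z\gamma_iy)$ that are empty, and the number that begin with each letter.
\end{lemma}

\begin{proof}
Sort the $\gamma_i$ by length and merge equal ones, recording multiplicities. Let $t=|z|$, $t'=|y|$ and $\tau=\min(t,t')$. For a word $\gamma$ of the list let $\ell=|\gamma|+1$, and call $\gamma$ \textit{young} while $\tau<3\ell$, and \textit{old} afterwards.

For young $\gamma$ we store the reduced product in a double-ended queue, using only the first $5\ell$ letters of $y$ and of $z$. This costs $O(\ell)$ in all. It gives the correct first letter unless $t>5\ell$, in which case that letter is $\bar z_t$. A single counter records the words known to begin with $\bar z_t$.

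For old $\gamma$, the word $x=\red(\gamma y)$ only grows. It has a fixed \textit{offset} $o$, with $|o|<\ell$, such that $|x|=t'-o$ and $x_j=y_{j+o}$ for $\ell\le j\le|x|$. Call $\gamma$ \textit{alive} while one of $x,z$ is a prefix of the other. Once this fails, $\red(\bar zx)$ always begins with $\bar z_t$, and we add $\gamma$ to the counter. An alive word satisfies
\begin{equation}\label{match}
z_j=y_{j+o}\qquad(\tau/3\le j\le\min(t,t'-o)).
\end{equation}
It is determined by its offset, since $\gamma=z_1\cdots z_j(y_1\cdots y_{j+o})^{-1}$ in the free group for $j=\lceil\tau/3\rceil$. We keep the alive words in a list sorted by offset. When $\gamma$ becomes old, this list has fewer than $2\ell$ entries, so testing and inserting $\gamma$ costs $O(\ell)$.

For an alive word, $\red(\bar zx)$ begins with $\bar z_t$ if $o>t'-t$, is empty if $o=t'-t$, and begins with $y_{t+1+o}$ if $o<t'-t$. Let $o_1$ be the largest offset of the last kind. For any other two, $o$ and $o'$, equation (\ref{match}) gives
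\[y_{t+1+o}=z_{t+1+o-o_1}=y_{t+1+o+o'-o_1},\]
since offsets are less than $\tau/3$ in absolute value. The right side is symmetric in $o$ and $o'$. So all words of the last kind, except possibly one, have the same first letter. When $z$ grows, only words of this kind can cease to be alive, and two comparisons determine which do. The case where $y$ grows is symmetric, by inverting the $\gamma_i$ and exchanging $y$ and $z$.

Finally $t'-t$ changes by one at each step. So the total multiplicity of each kind is updated in constant time per step and per deletion.
\end{proof}

\begin{proposition}\label{stagecost}
Let $\rho=\rank(H)$. A stage making $L$ moves can be carried out in time $O((rn+\rho r^4)\log n+\rho r^4L)$.
\end{proposition}

\begin{proof}
Start a new \textit{epoch} at each phase and before each move containing a reversal. There are $O(r\log n)$ epochs, and $\Gamma$ always has $O(n)$ edges. In each epoch, apply Lemma~\ref{data} to the arcs between each ordered pair of pegs; if the two pegs coincide, append each letter to $y$ and then to $z$. The components containing branch vertices carry $O(\rho)$ lifts of pegs, and we update them directly, in time $O(\rho r)$ per move. So we know the links of the vertices of $\Gamma$ that carry pegs, which determine the gains.

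At the end of an epoch we rewrite $\Gamma$. The cancellations in each $\bar z\gamma y$ are found by constant time longest common extension queries, after linear preprocessing \cite{Gus}. So far, an epoch with $L'$ moves costs $O(n+\rho r^3L'+r^3)$.

Maximizing $g_d(C)-\theta|C|$ is a hypergraph min-cut problem. The source is $d$, the other edges of $\Delta$ are merged into a sink, and each peg is joined to the sink with additional capacity $\theta$. Hyperedges with three or more elements have total size $O(\rho)$. Replacing each of them by the usual pair of auxiliary nodes gives a network with $O(r+\rho)$ nodes and $O(r^2+\rho)$ edges, whose simple paths have length $O(r)$. Karzanov's algorithm if $\rho\le r$, and Dinic's otherwise, then takes time $O(\rho r^3)$, see \cite{Sch}. We solve $O(r)$ such problems per move and per phase.
\end{proof}

\subsection{Compressed inputs}\label{compressed}

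A \textit{straight-line program} is an acyclic list of rules $X\to X'X''$ producing one word. We use two known tools.

First, lengths, numbers of occurrences of factors of length at most 2, longest common prefixes, and free and cyclic reductions can be computed from programs in polynomial time. One may also allow rules that extract a factor at given positions: such \textit{composition systems} convert to programs in polynomial time. See \cite{Schl}.

Second, given word equations and the lengths of the unknowns in binary, one can in polynomial time decide solvability and compute a program for the lexicographically least solution (Plandowski and Rytter \cite{PR}).

Let $u$ be given by a program of size $s\ge r$, so that $n\le2^s$, and add a rule producing $u^2$. For each letter or non-terminal $X$, we store a program for the reduced loop $\pi(X)$ representing it in the current graph. Let $N$ be the largest length of these loops.

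\begin{lemma}\label{cstage}
A stage can be performed in time polynomial in $s$ and in the size of the stored programs. It multiplies $N$ by at most $2^{O(s^2)}$.
\end{lemma}

\begin{proof}
Each rule of a program for the cyclic reduction of $\pi(u)$ creates at most one new arc. So the number $\sigma$ of distinct arcs is polynomial, and we can compute them with their multiplicities. Inequalities (\ref{super}), (\ref{posi}) and Lemma~\ref{transfer} hold for arbitrary non-negative multiplicities, with $f$ counting the lifts of arcs whose pegs are separated.

We start with zero multiplicities and introduce their binary digits one at a time, most significant first. Each time we restore the absence of positive gains. After a new digit, we have $g_d(C)\le\mu(C):=\sum_{p\in C}\mu(p)$ for all $d,C$, where $\mu(p)=2\sigma$. We lower $\mu$ to zero one unit at a time, and restore these inequalities after each unit, as follows.

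When $\mu(p)$ has been lowered, every violating pair $(d,C)$ has $g_d(C)=\mu(C)+1$ and $p\in C$. By (\ref{posi}), all such pairs have the same $d$. Move an inclusion-minimal violating set $C$ along $d$. By Lemma~\ref{transfer}, a violating pair $(a,D)$ after the move has $a\ne\bar d$, $g'_a(D)=\mu(D)+1$ and $D\supseteq C$. So we can iterate, and the moved set only grows. There are thus at most $m$ runs of moves with constant $C$.

A run follows the longest reduced path along which $C$ gains $\mu(C)+1$ at every step. Along a reduced path, the length of each arc is a convex function of time. During a run their weighted sum is affine and decreasing, so some arc shrinks at every step. Hence the path is a prefix of that arc or of its inverse. By convexity, we find it by binary search on each arc.

There are $O(s\sigma m^2)$ runs, and each adds polynomially many rules, in terms of $\sigma$ and $m$, to one composition system describing the arcs and the paths traveled. At the end we substitute these paths in the $\pi(X)$ and reduce.

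After $L$ moves, arcs have length $O(n+L)$ and total weighted length $O(n(n+L))$. Each move decreases the latter, so each digit multiplies $n+L$ by $O(n)$. Thus $L\le2^{O(s^2)}$.
\end{proof}

Iterating this lemma could make the programs grow too fast. We prevent this with Dunwoody's tracks \cite{Dun}, computed through word equations as in \cite{SSS}.

Let $Y$ be the complex with one vertex, an edge for each letter of $A$ and each non-terminal, and a triangle for each rule. Its fundamental group is $F$. A rule $X\to X'X''$ gives factorizations without cancellation
\begin{equation}\label{tripod}
\pi(X')=PQ,\qquad\pi(X'')=\bar QR,\qquad\pi(X)=PR.
\end{equation}
Map $Y$ to $G$ by sending the edge $X$ along $\pi(X)$ and each triangle to its tripod. The \textit{tracks} over an edge of $G$ are the components of the preimage of its midpoint.

The map factors through the graph $G^\#$ dual to the tracks. Since $Y\to G^\#$ is onto on fundamental groups, $G^\#$ is a marked graph. Up to complement, the cut of an edge $e$ of $G$ is the sum of the cuts of the tracks over $e$, with one lift of each. The weight of $e$ is the sum of their weights, because in both graphs a weight is the number of occurrences in $\pi(u^2)$ minus the number in $\pi(u)$.

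\begin{lemma}\label{tracks}
One can compute in polynomial time a marked graph $G'$, obtained from $G^\#$ by collapsing a forest, such that every track has the same cuts as a surviving track over the same edge of $G$. The new programs have size polynomial in $s$ and $\log N$ only, $N$ does not increase, and each edge of $G'$ has a single track over it.
\end{lemma}

\begin{proof}
Tracks correspond to classes of positions under the identifications (\ref{tripod}). Call a track over $e$ \textit{extreme} if it contains the first or last occurrence of $e^{\pm1}$ in one of the words $P,Q,R,\pi(X)$. If a track is not extreme, then the next occurrences of $e^{\pm1}$ on one side of it form a parallel track, which has the same cuts. Repeating this leads to an extreme track. So the other tracks form a forest in $G^\#$, which we collapse. There remain $O(s)$ tracks per edge of $G$.

Regard (\ref{tripod}) and the inverse equalities as word equations with prescribed lengths, with separate unknowns for inverses. Two positions lie in the same oriented track exactly when forcing distinct letters on them makes the system unsolvable. Force a different letter on each oriented extreme track, and add a blank as least letter of the alphabet. The least solution is blank elsewhere, and erasing blanks gives the loops $\pi(X)$ in $G'$. Their first letters, last letters and factors of length 2 determine the vertices of $G'$. The equations depend only on the input program and on lengths at most $N$, whence the size bound. Erasing blanks preserves the identifications among the other positions, whence the last claim.
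\end{proof}

\section{Counting complete graphs}\label{s4}

In this section $H=\langle u\rangle$, where $u$ is cyclically reduced of length $n$ and lies in no proper free factor. Let $\Aut_u$ be the stabilizer in $\Aut(F)$ of its conjugacy class.

The weights of a complete pruned graph are at most $n$, since cuts of weight at most $n$ span all cuts. They are positive, since the components of $G_1$ carry proper free factors. A \textit{$j$-prefix} is the sequence of the first $j$ edges of such a graph, each viewed as an $F$-orbit of pairs of complementary cuts. Our aim is the following bound.

\begin{proposition}\label{extend}
Up to the elements of $\Aut_u$ that fix it, a $j$-prefix has $O_r(n^{2j})$ extensions to a $(j+1)$-prefix.
\end{proposition}

\subsection{Minimum cuts of a piece}

Fix a complete pruned graph $G$ with the given prefix and more than $j$ edges. We now write $\lambda$ for the weight of $e_{j+1}$, which is the least weight of a cut outside $S_j$. In any extension, a cut of the next edge has weight $\lambda$ and splits $\partial K$ for some piece $T'$ of $G_j$. Up to translation there are at most $r$ choices for this piece, and we fix one.

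The cut is nested with the pegs of $T'$, so it splits none of them. It is thus a clopen subset of the space $Z=\partial K\cup P$ obtained from $\partial F$ by shrinking the cut of each peg to a point. The group $K$ acts freely on the set $P$ of pegs, with at most $2j$ orbits. If $j\ge1$, each coset $g\langle u\rangle$ whose axis meets $T'$ defines a \textit{chord}: the ordered pair of pegs through which the axis enters and leaves. The weight of a clopen subset of $Z$ is the number of chords it splits.

If $j=0$, we use artificial pegs. We let $P=F$ and $Z=F\cup\partial F$, with chords $(g,gu)$, and define weights by counting split chords. A clopen subset of $Z$ then weighs at least as much as its part in $\partial F$. In the universal cover of any marked graph, attach the peg $g$ at $gx$, where $x$ is a vertex on the axis of $u$. This extends the edge cuts to $Z$ without changing their weights.

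Until the end of the section, cuts are clopen subsets of $Z$. The \textit{trace} of $U$ is $\partial U=U\cap\partial K$. A cut is \textit{essential} if it splits $\partial K$, and it then has weight at least $\lambda$. A \textit{minimum cut} is an essential cut of weight $\lambda$. A cut is \textit{simple} if it is nested with its $K$-translates.

A \textit{symmetry} consists of $\alpha\in\Aut(K)$ and a permutation $\phi$ of $P$, with $\phi(gp)=\alpha(g)\phi(p)$, that maps each peg and each chord to one of its $K$-translates. It is induced by an element of $\Aut_u$ fixing the prefix. This is clear for $j=0$. For $j\ge1$, collapse the components of $G_j$ to obtain a graph of groups with trivial edge groups, and write $\phi(p)=c_pp$ for orbit representatives $p$. Apply $\alpha$ to the vertex group $K$, replace each edge $p$ by $c_pp$, and fix everything else. A passage $\bar p\gamma q$ of $u$ through this vertex is a chord $(p,\gamma q)$. It is unchanged, since the condition on chords reads $c_p^{-1}\alpha(\gamma)c_q=\gamma$.

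So it suffices to count simple minimum cuts up to symmetries. We use two standard facts on cuts in graphs, the first of which underlies the cactus theorem \cite{DKL}.

\begin{fact}\label{half}
Let $V,W$ be minimum cuts whose traces cross. The four sets into which they divide $Z$ are essential, and their weights add up to $4\lambda$ minus twice the number of chords split by both $V$ and $W$. So there is no such chord, and all four weights equal $\lambda$. It follows that $V$ contains both ends of exactly $\lambda/2$ of the chords split by $W$, and no end of the others.
\end{fact}

\begin{fact}\label{triple}
For any cuts $U,V,W$, the sum $f(U)+f(V)+f(W)$ is at least
\[f(U\cap V\cap W)+f(U\setminus(V\cup W))+f(V\setminus(U\cup W))+f(W\setminus(U\cup V)).\]
Indeed these four sets are disjoint. A chord leaving one of them is split by at least one of $U,V,W$, and a chord joining two of them is split by two.
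\end{fact}

\subsection{Counting traces}

If $K$ is cyclic, essential cuts have only two possible traces. So assume here that $\rank(K)\ge2$. Then no $g\ne1$ preserves a non-trivial clopen subset of $\partial K$, since that set and its complement would both contain the fixed points of $g$.

Let $\calE$ be the set of cuts of the edges of $T'$ of weight $\lambda$. They are pairwise nested minimum cuts. They have distinct traces, by the previous remark and because indices in $G$ are positive.

We use the following theorem of Matou\v sek, Sedgwick, Tancer and Wagner \cite{MSTW}. Consider two systems of properly embedded arcs, with $a$ arcs in all, on a compact surface, orientable or not. If the arcs within each system are disjoint, then some homeomorphism fixing the boundary pointwise moves the second system so that it crosses the first $O(a^4)$ times. The constant does not depend on the surface.

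\begin{lemma}\label{untangle}
Every simple minimum cut $U$ is carried by a symmetry to a cut whose trace crosses $O(r^4)$ traces of members of $\calE$.
\end{lemma}

\begin{proof}
We may assume that $\partial U$ crosses one of these traces, and hence equals none of them.

We first remove the crossings that involve only pegs. Add to $U$ each $E\in\calE$ with $\partial E\subseteq\partial U$, and remove each $E$ with $\partial E\cap\partial U=\emptyset$. Only the finitely many $E$ crossing $U$ have any effect, and by (\ref{sub}) each operation yields a minimum cut with the same trace. This procedure preserves inclusions and commutes with translation and complement, so the result is simple. We may thus assume that $U$ crosses a member of $\calE$ only if their traces cross.

The members of $\calE$ and the translates of $U$ define two nested families of walls on the dense subset $P$ of $Z$. Two pegs are separated by finitely many walls. Let $X$ be the dual CAT(0) square complex \cite{Sag,Nica}; compare Guirardel's core \cite{Gui}. Each peg defines a vertex of $X$. The group $K$ acts freely on walls, hence on edges and squares, and there are finitely many orbits of squares.

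The hyperplane of a wall $W$ is a finite tree, whose edges correspond to the walls crossing $W$. By Fact~\ref{half}, and since $\lambda>0$, three pairwise disjoint sides of walls cannot all cross $W$. So this tree is a path, and the walls crossing $W$ have sides $V_1\subset\cdots\subset V_l$. In particular, every edge of $X$ lies in at most two squares.

By Fact~\ref{half} again, a chord split by $W$ has both ends in $V_1$ or both ends outside $V_l$. A combinatorial geodesic joining its pegs therefore crosses the hyperplane of $W$ at an extremity. Hence such geodesics use only edges that lie in at most one square.

Now replace a small neighborhood of each vertex by the mapping cylinder of an equivariant map from its link to a Cayley tree of its stabilizer. This gives a simply connected complex $\tilde X$ on which $K$ acts freely. We place the pegs equivariantly in these trees. In $\tilde X/K$, the truncated squares form a compact surface $\Sigma$, attached to the rest along its boundary only. Each chord is represented by a path whose projection avoids the interior of $\Sigma$. The walls of $\calE$ give fewer than $2r$ disjoint proper arcs in $\Sigma$, and $U$ gives one embedded proper arc $\beta$.

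By the theorem above, there is a homeomorphism $h$ of $\Sigma$ fixing $\partial\Sigma$ such that $h(\beta)$ crosses the other arcs $O(r^4)$ times. Extend $h$ by the identity, and lift it to a homeomorphism $\tilde h$ of $\tilde X$. This lift is equivariant with respect to an automorphism of $K$. On each peg, and on the path of each chord, it agrees with an element of $K$. So it defines a symmetry $\phi$.

If $\tilde\beta$ is the hyperplane of $U$, the pegs of $\phi(U)$ are those on one side of $\tilde h(\tilde\beta)$. Hence $\phi(U)$ is nested with every member of $\calE$ whose hyperplane misses $\tilde h(\tilde\beta)$.
\end{proof}

\begin{lemma}\label{fewtraces}
Up to symmetries, simple minimum cuts have $O_r(1)$ traces.
\end{lemma}

\begin{proof}
Translations are symmetries. So by Lemma~\ref{untangle}, it suffices to count up to translation the traces $\partial U$ that cross at most $\ell=O(r^4)$ traces from $\calE$.

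Collapse the edges of $T'$ of weight greater than $\lambda$. At a vertex $y$ of the resulting tree, with stabilizer $K_y$, there are fewer than $4r$ orbits of outgoing edges $d$. Their traces $\partial[d]$, together with $\partial K_y$, partition $\partial K$. Since $G$ is complete, $U$ does not split $\partial K_y$ (Lemma~\ref{span}). The \textit{pattern} at $y$ records which of these sets are inside $U$, outside $U$, or split.

As in Lemma~\ref{leaf}, either the edges whose traces are crossed form a subtree with at most $\ell$ edges, or there is a vertex at which nothing is split; we then take that vertex as the subtree. The patterns at the vertices of the subtree determine $\partial U$. Exploring it one vertex at a time, we need only bound the number of patterns at $y$ with a prescribed split edge, and, for the first vertex, the number of patterns up to $K_y$.

If $K_y=1$, there are at most $3^{4r}$ patterns. Otherwise we may assume, by complementing, that $U$ misses $\partial K_y$. The set $D$ of edges $d$ at $y$ such that $\partial[d]$ meets $U$ is then finite and non-empty.

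Suppose that $\partial[d]$ and $g\partial[d]$ are both inside $U$, with $1\ne g\in K_y$. Then $\partial U$ and $g\partial U$ meet, miss $\partial K_y$ and are nested, so one contains the other. This forces $gD=D$, which is impossible. Hence $|D|\le M:=4r+\ell$.

Call a finite non-empty set of edges at $y$ \textit{good} if the union of their traces is the trace of a minimum cut. Singletons are good. By (\ref{sub}), non-empty intersections of good sets are good, and so is $D$, as one sees by adding its edges to $U$ one at a time.

A good set has at most two minimal good proper supersets. Indeed three of them would pairwise intersect in that set, and Fact~\ref{triple} would give $3\lambda\ge4\lambda$. So a given edge lies in at most $2^M$ good sets of size at most $M$, and each supports at most $2^M$ patterns. This proves both bounds.
\end{proof}

\subsection{Placing the pegs}

\begin{lemma}\label{place}
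Let $j\ge1$. Up to symmetries, at most $(21n)^{2j}$ simple minimum cuts have a given trace.
\end{lemma}

\begin{proof}
The translates of a simple essential cut $U$ are dual to a $K$-tree $\Theta$ with one orbit of edges and trivial edge stabilizers. This tree, with its edge for $U$, depends only on $\partial U$. Indeed it is a line if $K$ is cyclic, and otherwise the translates of $U$ and $U^c$ are ordered like their traces.

So the simple cuts with this trace correspond to equivariant maps $x$ from $P$ to the vertices of $\Theta$. The weight of the cut is the sum of the distances $d(x(p),x(q))$ over the orbits of chords $(p,q)$. Call $x$ \textit{optimal} if this sum is $\lambda$; recall that $\lambda\le n$.

Let $\Lambda$ be a component of the graph formed by pegs and chords, with stabilizer $L$ and with $m$ orbits of pegs under $L$. Different $K$-orbits of components can be placed independently. So it suffices to show that optimal maps have at most $(21n)^m$ restrictions to $\Lambda$, up to symmetries supported on $K\Lambda$. Each $c\in K$ centralizing $L$ gives such a symmetry, namely $gp\mapsto gcp$ for $g\in K$ and $p\in\Lambda$.

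If $L$ fixes a vertex of $\Theta$, optimal maps are constant on $\Lambda$. Their value is unique if $L\ne1$, and has at most two possibilities up to symmetry if $L=1$.

Assume now that $L$ fixes no vertex, so that $\Lambda$ is infinite. For $p\in\Lambda$, let $X_p$ be the set of values $x(p)$ for optimal $x$. We claim that $X_p$ lies on a geodesic. Otherwise three optimal maps send $p$ into three disjoint half-trees. The preimages of these half-trees under the respective maps define minimum cuts with disjoint traces, all containing $p$. By Fact~\ref{triple} their intersection has weight 0. But it has empty trace, so it is a finite set of pegs containing $p$, and some chord of $\Lambda$ leaves it. This proves the claim.

A spanning tree of $\Lambda/L$ provides generators $g$ of $L$ such that $p$ is joined to $gp$ by a path using each orbit of chords at most twice. They move each point of $X_p$ by at most $2n$. Suppose that two points of $X_p$ are more than $20n$ apart. Each generator shifts the segment between them along itself by at most $2n$, except within $2n$ of its ends. The commutator of two generators then fixes a middle edge, and so is trivial. Thus either $L$ is cyclic, or $|X_p|\le21n$ for all $p$ and we are done.

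Finally let $L=\langle g\rangle$. The symmetry with $c=g$ shows that each $X_p$ is $g$-invariant, so by the claim it lies on the axis of $g$. The translation length of $g$ is at most $2n$. Up to symmetry, one peg thus has at most $2n$ positions. Choose the other orbit representatives in a lift of the spanning tree through this peg. They lie on the axis within distance $n$ of it, so each has at most $2n+1$ positions.
\end{proof}

Proposition~\ref{extend} follows from Lemmas~\ref{fewtraces} and~\ref{place}; for $j=0$, only traces matter.

\section{Main results}\label{s5}

\subsection{Fast minimization}

\begin{theorem}\label{main1}
The WMP for words and cyclic words of length $n$ can be solved in time $O(r^5n\log^2n)$. For a subgroup of rank $\rho$ given by a Stallings graph with $n$ edges, or for its conjugacy class, it can be solved in time $O(\rho r^5n\log^2n)$.
\end{theorem}

\begin{proof}
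Run the rounds of Proposition~\ref{rounds} and collapse a maximum spanning tree. The result is a minimal rose by Proposition~\ref{rose}.

There are $O(r^2\log n)$ stages. Each move decreases the total weight of the subdivided graph, and by Lemma~\ref{global} the two halves of an edge finish a stage with equal weights. So there are at most $4n$ moves in all. By Proposition~\ref{stagecost}, the stages cost
\[O\bigl((r^3n+\rho r^6)\log^2n+\rho r^4n\bigr),\]
which is $O(\rho r^5n\log^2n)$ since $r\le n$. Blowing up and pruning costs $O(rn+\rho r^4)$ per round.

Each epoch, subdivision, blow-up or collapse is an explicit homotopy equivalence. Choosing spanning trees turns these into automorphisms, whose product we output. For words and subgroups we also track a base point in $\Gamma$. Before each epoch we move it to the origin of a lift of a peg, if there is one, and it then travels with that peg. We record the corresponding conjugations. All this fits within the same bound.
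\end{proof}

\begin{theorem}\label{main2}
Given a straight-line program for a word $u$, one can compute programs for a shortest word $v$ in its orbit, and for the images of the letters under an automorphism taking $u$ to $v$, in time polynomial in $r$ and in the size of the program.
\end{theorem}

\begin{proof}
We use the notation of Section~\ref{compressed}. Before each round, apply Lemma~\ref{tracks} and prune. This does not increase $\Psi$, by Lemma~\ref{progress}, and each edge now has a single track. Let $G$ be this graph and $w_j$ its weights. Skip the stages with $w_i=0$, whose edges are already settled. Perform every other stage $i$ by Lemma~\ref{cstage}, and follow it by Lemma~\ref{tracks}.

Moves affect neither the occurrences of $e_1,\ldots,e_{i-1}$ in the $\pi(X)$ nor their identifications. So these edges still have single tracks, and keep their cuts. For $j=i,\ldots,k$ in turn, let $t_j$ be a lightest surviving track over $e_j$ outside $S_{j-1}$. If $f(t_j)>w_j/2$, then it is the only track over $e_j$ outside $S_{j-1}$. In that case $t_j$ and $e_j$ have the same cuts modulo $S_{j-1}$, and the tracks over $e_1,\ldots,e_j$ span $S_j$. In particular, membership in $S_j$ can be tested by computing an index.

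If this happens for all $j$, replace each $e_j$ by $t_j$, collapse the remaining tracks, and continue the round. The requirements of stage $i$ still hold.

Otherwise, consider the first $j$ with $f(t_j)\le w_j/2$. Then $f(t_j)<w_j$, so $t_j\notin S(G,f(t_j))$ and the level of $G$ is less than $w_j$. We prune and end the round. It has decreased $\Psi$, by Lemma~\ref{progress} applied to the sets of surviving tracks over the successive edges.

As in Proposition~\ref{rounds}, the graph is complete after $O(rs)$ rounds. A blow-up multiplies $N$ by $O(r)$, so $\log N=O(r^2s^3)$ throughout. By Lemma~\ref{tracks} the programs keep polynomial size. Finally, collapse a maximum spanning tree, reduce $\pi(u)$ cyclically, and conjugate the images of the letters accordingly.
\end{proof}

\subsection{The number of shortest words}

\begin{theorem}\label{main3}
An automorphic orbit whose minimum length is $n\ge1$ contains $O_r(n^{(2r-1)(2r-2)})$ cyclic words of length $n$, and hence $O_r(n^{4r^2})$ words of length $n$.
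\end{theorem}

\begin{proof}
Let $u$ be a shortest word of the orbit, and suppose first that it lies in no proper free factor. A pruned graph is determined by the cuts of its at most $2r-1$ edges. By Proposition~\ref{extend}, the number of complete pruned graphs up to $\Aut_u$ is $O_r(n^b)$, where
\[b=\sum_{j=0}^{2r-2}2j=(2r-1)(2r-2).\]
By Proposition~\ref{rose}, every shortest cyclic word of the orbit is obtained by reading $u$ in one of these graphs, after collapsing a spanning tree and labeling the remaining edges. There are $O_r(1)$ ways to do so, and graphs equivalent under $\Aut_u$ give the same cyclic words.

In general, let $A'$ be the set of generators occurring in $u$. Then $u$ lies in no proper free factor of $F(A')$. Otherwise some rose for $F(A')$ would have an edge of weight 0, and by the proof of Proposition~\ref{rose} so would every minimal rose. Thus $F(A')$ is the smallest free factor containing $u$. An automorphism taking $u$ to another shortest word $v$ therefore maps $F(A')$ onto the subgroup generated by the letters of $v$. So, up to a permutation of $A$, the word $v$ lies in the orbit of $u$ under $\Aut(F(A'))$. We conclude by the first case, or trivially if $|A'|=1$.
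\end{proof}

\subsection{Consequences}

Whitehead's theorem states that any two shortest cyclic words in an orbit are joined by a sequence of Whitehead automorphisms along which the length is constant \cite[Sec.~I.4]{LS}. So Theorem~\ref{main3} bounds the number of cyclic words visited in the second step of his algorithm. Each is processed in time $O_r(n)$, by storing least rotations in a trie.

\begin{corollary}
In every fixed rank $r$, Whitehead's algorithm decides in time $O_r(n^{4r^2})$ whether two words, or two cyclic words, of length at most $n$ lie in the same automorphic orbit.
\end{corollary}

Primitive words are those whose orbit contains a letter, so Theorems~\ref{main1} and~\ref{main2} give the following.

\begin{corollary}
Primitivity of a word of length $n$ can be decided in time $O(r^5n\log^2n)$. Primitivity of a compressed word is in {\rm\textsf{P}}, even when the rank is part of the input.
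\end{corollary}

\subsection{A few open questions}

\paragraph{Linear time?}
In fixed rank, Theorem~\ref{main1} is optimal for words up to a factor $\log^2n$, which we have not been able to remove. For subgroups whose rank is comparable to $n$, we obtain no subquadratic bound.

\paragraph{The exact degree}
Under her hypothesis, Lee \cite{Lee} bounds the number of shortest cyclic words by a polynomial of degree $2r-3$. Our degree is quadratic in $r$ because the pegs are placed anew for each edge. Does the degree $2r-3$ hold for all orbits?

\paragraph{Equivalence without enumeration}
In our count, only Lemma~\ref{place} contributes a factor depending on $n$. A canonical way of placing the pegs might lead to an algorithm for the equivalence problem whose exponent does not depend on $r$.

\begin{thebibliography}{99}\small
\bibitem{CM} C. Cashen, N. Macura. Line patterns in free groups. \textit{Geom. Topol.} 15 (2011).
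\bibitem{CV} M. Culler, K. Vogtmann. Moduli of graphs and automorphisms of free groups. \textit{Invent. Math.} 84 (1986).
\bibitem{DD} W. Dicks, M. Dunwoody. \textit{Groups acting on graphs}. Cambridge University Press, 1989.
\bibitem{DKL} E. Dinitz, A. Karzanov, M. Lomonosov. On the structure of a family of minimal weighted cuts in a graph. In \textit{Studies in Discrete Optimization}, Nauka, 1976.
\bibitem{Dun} M. Dunwoody. The accessibility of finitely presented groups. \textit{Invent. Math.} 81 (1985).
\bibitem{GR} M. Goemans, V. Ramakrishnan. Minimizing submodular functions over families of sets. \textit{Combinatorica} 15 (1995).
\bibitem{GH} R. Gomory, T. C. Hu. Multi-terminal network flows. \textit{J. SIAM} 9 (1961).
\bibitem{Gui} V. Guirardel. C\oe ur et nombre d'intersection pour les actions de groupes sur les arbres. \textit{Ann. Sci. \'Ec. Norm. Sup.} 38 (2005).
\bibitem{Gus} D. Gusfield. \textit{Algorithms on strings, trees, and sequences}. Cambridge University Press, 1997. For integer alphabets, see M. Farach, Optimal suffix tree construction with large alphabets, \textit{FOCS} 1997.
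\bibitem{Kgen} I. Kapovich. Generic-case complexity of Whitehead's algorithm, revisited. arXiv:1903.07040.
\bibitem{Kcomp} I. Kapovich. Compressed primitivity problem in free groups. arXiv:2607.21499.
\bibitem{Khan} B. Khan. The structure of automorphic conjugacy in the free group of rank two. \textit{Contemp. Math.} 349 (2004).
\bibitem{Lee} D. Lee. Counting words of minimum length in an automorphic orbit, arXiv:math/0311410; A tighter bound for the number of words of minimum length in an automorphic orbit, arXiv:math/0401269.
\bibitem{LS} R. Lyndon, P. Schupp. \textit{Combinatorial group theory}. Springer, 1977.
\bibitem{MSTW} J. Matou\v sek, E. Sedgwick, M. Tancer, U. Wagner. Untangling two systems of noncrossing curves. \textit{Israel J. Math.} 212 (2016). arXiv:1302.6475.
\bibitem{MS} A. Myasnikov, V. Shpilrain. Automorphic orbits in free groups. \textit{J. Algebra} 269 (2003).
\bibitem{NS} P. Nguyen, D. Stehl\'e. Low-dimensional lattice basis reduction revisited. \textit{ACM Trans. Algorithms} 5 (2009).
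\bibitem{Nica} B. Nica. Cubulating spaces with walls. \textit{Algebr. Geom. Topol.} 4 (2004).
\bibitem{PR} W. Plandowski, W. Rytter. Application of Lempel--Ziv encodings to the solution of word equations. \textit{ICALP} 1998.
\bibitem{RVW} A. Roig, E. Ventura, P. Weil. On the complexity of the Whitehead minimization problem. \textit{Internat. J. Algebra Comput.} 17 (2007). arXiv:math/0608779.
\bibitem{Sag} M. Sageev. Ends of group pairs and non-positively curved cube complexes. \textit{Proc. London Math. Soc.} 71 (1995).
\bibitem{SSS} M. Schaefer, E. Sedgwick, D. \v Stefankovi\v c. Algorithms for normal curves and surfaces. \textit{COCOON} 2002.
\bibitem{Schl} S. Schleimer. Polynomial-time word problems. \textit{Comment. Math. Helv.} 83 (2008).
\bibitem{Sch} A. Schrijver. \textit{Combinatorial optimization}. Springer, 2003.
\bibitem{Wh} J. H. C. Whitehead. On equivalent sets of elements in a free group. \textit{Ann. of Math.} 37 (1936).
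\end{thebibliography}

\end{document}
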